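\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title{The Boltzmann--Grad limit without Gaussian tails\\ via bilinear estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

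\begin{document}
\maketitle

\begin{abstract}
We derive the Boltzmann equation from deterministic hard spheres in $\R^d$, $d\ge2$, without the Gaussian decay in velocity assumed in Lanford's theorem. For a rare gas the limit holds for all times, and two velocity moments suffice. For large data it holds for a short time under a polynomial moment condition, in particular for every nonnegative Schwartz function. The main tool is a transversality estimate, applied first to two free flows and then to a free flow and an arbitrary trajectory.
\end{abstract}

\noindent\textbf{MSC 2020}: 35Q20, 82C40

\tableofcontents

\section{Introduction}
This paper concerns the derivation from Newton's laws of the Boltzmann equation
\begin{equation}\tag{BE}\label{BE}
\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad f(0)=f^0,
\end{equation}
for $x,v\in\R^d$, $d\ge2$. Here $Q=Q^+-Q^-$ is the hard-sphere operator
\[
Q(f,f')(v)=\int_{\R^d}\int_{S^{d-1}}\big(f(v^*)f'(u^*)-f(v)f'(u)\big)\,((v-u)\cdot\omega)_+\dd\omega\dd u,
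\]
with
\begin{equation}\label{law}
v^*=v-((v-u)\cdot\omega)\omega,\qquad u^*=u+((v-u)\cdot\omega)\omega .
\end{equation}

The microscopic model is the usual grand-canonical one. Let $\eps\in(0,1)$ and $\mu=\eps^{1-d}$. The initial configuration $Z$ is a Poisson process on $\R^d\times\R^d$ of intensity $\mu f^0$, conditioned on all positions being more than $\eps$ apart. Its points are the positions and velocities of spheres of diameter $\eps$, which move freely and collide according to \eqref{law}. Let $z_i(t)=(x_i(t),v_i(t))$ be the state of particle $i$, and put
\[
\pi^{(n)}_t=\mu^{-n}\sum_{i_1,\dots,i_n\text{ distinct}}\delta_{(z_{i_1}(t),\dots,z_{i_n}(t))}.
\]
Then $\pi_t^{(1)}$ is the empirical measure, and the density $F^\eps_n(t)$ of $\E\pi_t^{(n)}$ is the $n$-th correlation function.

Lanford \cite{Lan75} proved that $F_n^\eps(t)\to f(t)^{\otimes n}$ for short times, assuming $f^0\le Ce^{-\beta|v|^2}$. This assumption is built into the method. Every collision in the Duhamel expansion costs a factor $|v-u|$, and a weight which absorbs arbitrarily many such factors and is preserved by the flow is provided by the exponential of the energy. The Cauchy theory of \eqref{BE}, on the other hand, works with polynomial weights. We address the question whether the particle system still converges for such data.

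Our starting point is the recent work of Niesdroy \cite{Nie26}. There the factor $|v-u|$ is cancelled by the Jacobian that arises when two free flows cross transversally, and \eqref{BE} is solved for small data in spaces of $L^1_v$ type with no velocity weight. We transfer this mechanism to the particle system. With $\jb v=(1+|v|^2)^{1/2}$, our norms are
\[
h^\sharp(x)=\norm{h}_{L^\infty(B(x,1))},\qquad
\norm{h}_{\W}=\int h^\sharp\dd x,\qquad
\norm{f}_{\X_k}=\int\jb v^k\norm{f(\cdot,v)}_\W\dd v .
\]

\begin{thm}[Boltzmann--Grad limit without Gaussian tails]\label{main}
Let $d\ge2$ and $0\le f^0\in\X_2$.
\begin{enumerate}
\item There is $\delta_0=\delta_0(d)>0$ such that, if $\norm{f^0}_{\X_0}\le\delta_0$, the statements below hold for every $T\in(0,\infty)$.
\item For every $A>0$ there is $k=k(d,A)$ such that, if $\norm{f^0}_{\X_0}\le A$ and $f^0\in\X_k$, they hold for some $T>0$ depending only on $d$, $A$ and $\norm{f^0}_{\X_k}$.
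\end{enumerate}
\begin{enumerate}[(i)]
\item \emph{Well-posedness.} Equation \eqref{BE} has exactly one nonnegative mild solution $f$ on $[0,T]$ in the sense of Definition~\ref{mild}.
\item \emph{Propagation of chaos.} For every $n\ge1$,
\[
\lim_{\eps\to0}\ \sup_{0\le t\le T}\norm{F_n^\eps(t)-f(t)^{\otimes n}}_{L^1}=0 .
\]
\item \emph{Law of large numbers.} For every measurable $\varphi$ with $|\varphi(x,v)|\le\jb v^2$,
\[
\lim_{\eps\to0}\ \sup_{0\le t\le T}\E\Big|\int\varphi\dd\pi^{(1)}_t-\iint\varphi f(t)\dd x\dd v\Big|=0 .
\]
\end{enumerate}
\end{thm}

\begin{remark}
Part 1 covers $f^0(x,v)=\rho(x)m(v)$, where $\rho$ is small in $\W$ and $m$ is any probability density of finite energy. The smallness does not depend on $m$, and $m$ need not be bounded or have finite entropy. Part 2 covers Schwartz data of any size, as well as localized data with exponential, stretched exponential or sufficiently steep power-law tails.

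The theorem gives no rate of convergence. For large data the exponent $k$ depends on $A$, and we do not reach the whole lifespan of the solution.
\end{remark}

\begin{remark}
Transversality bounds every collision tree without velocity weights. The difficulty lies with recollisions, after which a particle no longer follows a controlled number of straight lines. We do not expand these events. We collect all particles which may be affected by them in one \emph{contaminated} set, and the only information we use on its motion is the conservation of energy. The set is defined so that it does not change when uncontaminated particles are deleted. For this reason it cannot aim at them, and transversality gives a linear Gronwall inequality for its size.
\end{remark}

\subsection{Comments on the literature}
Detailed proofs of Lanford's theorem and its extension to short-range potentials are given in \cite{CIP94,GST13,PSS14}. Illner and Pulvirenti \cite{IP86,IP89} obtained the limit for all times for a rare gas in vacuum, with data bounded by a small Gaussian in both $x$ and $v$. The theorems of Illner--Pulvirenti and of Lanford are the closest predecessors of parts 1 and 2, respectively.

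Deng, Hani and Ma \cite{DHM24} removed the restriction to short times, and their result has since been extended to classes of short-range potentials \cite{DJW26,Ope26}. The solution is assumed in \cite{DHM24,Ope26} to satisfy a uniform Gaussian bound, so these results and Theorem~\ref{main} do not imply each other. Qi \cite{Qi26} proved the kinetic limit for singular data, which may be unbounded and have infinite entropy. To our knowledge, no earlier derivation of the nonlinear equation \eqref{BE} from deterministic hard spheres allows polynomial tails.

Moment conditions are known to suffice for simpler particle models, namely kinetic annihilation \cite{MT10}, the Rayleigh gas \cite{MST18} and Kac's stochastic model \cite{Nor16}. For \eqref{BE} itself, polynomial weights are treated near equilibrium in \cite{GMM17} and for large planar data in \cite{Zhu26}.

Several of our tools have earlier sources. The cancellation of $|v-u|$ in an $L^1_v$ setting and the bound for the collision frequency along characteristics are taken from \cite{Nie26}. A related change of variables was used by Cercignani \cite{Cer88} for the Enskog equation. The parametrization of clusters by rigid translations follows \cite{BGSS22}. Signed expansions of the empirical measure appear in \cite{PS15}, and graphs of possible interactions were used for stochastic models in \cite{GM97}. We also use an inequality of Povzner type \cite{Pov62} and the weighted $L^1$ argument of Di Blasio \cite{DiB74}. The main new step is the treatment of recollisions in Section~\ref{sec_cont}.

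\subsection{Structure of the paper}
Section~\ref{sec_prelim} recalls two facts about the particle system and introduces the graph of possible collisions. Section~\ref{sec_bil} contains the transversality estimate and its consequences for the Duhamel series and for this graph. Section~\ref{sec_conv} controls the contaminated set and proves Theorem~\ref{main}.

\section{Notation and preliminaries}\label{sec_prelim}
Constants implied by $\lesssim$ depend only on $d$. Those in $O(\cdot)$ may also depend on quantities that have been fixed, and $o(\cdot)$ refers to $\eps\to0$. Velocities are right-continuous in time. We assume $f^0\neq0$.

\subsection{The flow and the initial measure}
A \emph{configuration} is a finite subset of $\R^{2d}$. It is \emph{admissible} if its positions are more than $\eps$ apart. By Alexander's theorem \cite{Ale75} (see also \cite[Chapter 4]{GST13}), Lebesgue-almost every admissible configuration has a global evolution with finitely many collisions in bounded time, which are binary, non-grazing and occur at distinct times. Almost surely this applies to all subsets of $Z$.

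\begin{lem}\label{lem_mecke}
For every measurable $H\ge0$, with $\mathbf z=(z_1,\dots,z_n)$,
\begin{equation}\label{mecke}
\E\sum_{z_1,\dots,z_n\in Z\text{ distinct}}H(\mathbf z,Z\setminus\mathbf z)
=\mu^n\int\E\big[H(\mathbf z,Z)\one_{\{Z\cup\mathbf z\text{ admissible}\}}\big]\prod_{l=1}^nf^0(z_l)\dd\mathbf z .
\end{equation}
If $\mathbf z$ is admissible, then $Z\cup\mathbf z$ is admissible with probability $1-O(n\eps)$.
\end{lem}

\begin{proof}
For the unconditioned Poisson process, \eqref{mecke} without the indicator is the multivariate Mecke equation \cite[Theorem 4.4]{LP17}. Apply it to $H$ times the indicator that the whole configuration is admissible. Since subsets of admissible configurations are admissible, division by the probability of admissibility gives \eqref{mecke}. By the case $n=1$, a ball of radius $\eps$ contains on average $O(\mu\eps^d)=O(\eps)$ centres.
\end{proof}

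\subsection{Function spaces}
The norm of $\W$ is translation invariant, and $(hh')^\sharp\le h^\sharp h'^\sharp$. For almost every $x$ we have $|h(x)|\le h^\sharp(y)$ whenever $|x-y|<1$. Let $h^\flat(y)=\norm{h}_{L^\infty(B(y,2))}$. Covering $B(0,2)$ by unit balls gives
\begin{equation}\label{atoms}
\int h^\flat\dd y\lesssim\norm{h}_\W,\qquad h^\sharp(x)\lesssim\int\one_{B(y,1)}(x)\,h^\flat(y)\dd y\quad\text{for all }x .
\end{equation}
Thus $\norm h_{L^1}\le\norm h_\W$ and $\norm h_{L^\infty}+\norm{h^\sharp}_\W\lesssim\norm h_\W$. For a function $\Psi\ge0$ of the velocity alone we write $|\Psi|_k=\int\jb v^k\Psi\dd v$. The free flow is $(U(t)F)(x,v)=F(x-tv,v)$.

\begin{definition}\label{mild}
A \emph{mild solution} on $[0,T]$ is a function $f\in C([0,T],L^1_{x,v})$ such that $|f(t)|\le U(t)F$ for some $F\in\X_2$ and
\[
f(t)=U(t)f^0+\int_0^tU(t-s)Q(f,f)(s)\dd s,\qquad 0\le t\le T.
\]
\end{definition}
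By \eqref{bilQ} below, the bound on $f$ makes $\jb v^2Q^\pm(|f|,|f|)$ integrable in $(t,x,v)$. In particular, mild solutions conserve mass and energy.

\subsection{Lines and diagrams}
Fix $T$ and a configuration $Z$. We record the trajectories that could occur if every collision were optional.

\begin{definition}
A \emph{line} $a$ has a support $S_a\subset Z$, a birth time $t_a$ and an affine trajectory $x_a:[0,T]\to\R^d$ with velocity $v_a$. Lines are formal expressions generated by two rules.
\begin{enumerate}[(a)]
\item Each particle has an \emph{initial line}, which is supported on that particle, is born at time $0$ and follows its free motion.
\item Two lines $a,b$ with disjoint supports have an \emph{encounter} $c=\{a,b\}$ if, for some $t_c\in(\max(t_a,t_b),T]$ and $\omega_c\in S^{d-1}$,
\[
x_b(t_c)=x_a(t_c)+\eps\omega_c,\qquad(v_a-v_b)\cdot\omega_c>0 .
\]
It creates two lines $(a,b)$ and $(b,a)$ with support $S_a\cup S_b$, which is also called the support of $c$. They are born at time $t_c$ at $x_a(t_c)$ and $x_b(t_c)$, with the velocities \eqref{law}.
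\end{enumerate}
We call $a,b$ the \emph{incoming} and $(a,b),(b,a)$ the \emph{outgoing} lines of $c$. Incoming lines are not terminated and may have further encounters.
\end{definition}

There are finitely many lines, because supports grow strictly. Let $\cG(Z)$ be the bipartite graph that joins each encounter to its four lines. For $S\subset Z$, the graph $\cG(S)$ is the part of $\cG(Z)$ supported in $S$. The connected components of $\cG(Z)$ are the graphs $\cG(\cC)$ for the sets $\cC$ of a partition of $Z$. We call these sets the \emph{components} of $Z$.

A subgraph is \emph{closed} if it contains the four lines and edges at each of its encounters, and the creating encounter of each of its non-initial lines. With $n$ initial lines and $r$ encounters it has $n+3r$ vertices and $4r$ edges. Hence a connected closed subgraph is a tree exactly when $r=n-1$. We then call it a \emph{diagram} with $n$ particles. The \emph{past} of a line is the smallest closed subgraph containing it, and it is a diagram.

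A diagram is \emph{defective} if it has two distinct lines $a,b$ which share none of its encounters and satisfy $|x_a(t)-x_b(t)|\le\eps$ for some $t\in[0,T]$. A component $\cC$ is \emph{regular} if $\cG(\cC)$ is a diagram and is not defective.

\begin{lem}\label{lem_graph}
\begin{enumerate}[(a)]
\item All components of a subset of a regular component are regular.
\item If $\cG(S)$ is connected, every diagram in $\cG(S)$ extends to a diagram in $\cG(S)$ that is defective or equal to $\cG(S)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $S\subset\cC$ with $\cC$ regular. The graph $\cG(S)$ is closed and has no cycles. The support of an encounter is the union of the supports of any two of its lines. So two lines of $\cG(S)$ which share an encounter in $\cG(\cC)$ also share it in $\cG(S)$, and no defect appears.

(b) Let $D$ be a maximal diagram containing the given one, with set of particles $S_0$. Suppose that $D\ne\cG(S_0)$, and take an encounter $c$ in $\cG(S_0)\setminus D$ with minimal support. Its incoming lines belong to $D$. Their supports are disjoint, so $c$ is the only encounter they share. Hence $D$ is defective.

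Suppose now that $D=\cG(S_0)$ and $S_0\ne S$. By connectedness the support of some encounter $\{a,b\}$ meets both $S_0$ and $S\setminus S_0$. If this support is minimal, then $S_a\subset S_0$ and $S_b\cap S_0=\emptyset$, up to exchanging $a$ and $b$. Adding the encounter, its outgoing lines and the past of $b$ to $D$ gives a larger diagram, which is impossible.
\end{proof}

\section{Bilinear estimates}\label{sec_bil}
We first prove the transversality estimate. It reduces the sums over collision sequences needed later to sums in the velocity variable alone, with a bounded kernel.

\subsection{Transversality}
Estimates \eqref{line} and \eqref{bil} are versions for $\W$ of the free-flow estimates in \cite[Lemma 3.1]{Nie26}. In \eqref{curve}, one of the two motions is allowed to be arbitrary.

\begin{lem}\label{lem_trans}
There is $C_0=C_0(d)$ such that for every $u\in\R^d$ and every continuous piecewise affine curve $x$ on a bounded interval $I$,
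\begin{equation}\label{curve}
\int_I|\dot x(s)-u|\,h^\sharp(x(s)-su)\dd s\le C_0\norm h_\W\Big(\min(1,|I||u|)+\int_I|\dot x(s)|\dd s\Big).
\end{equation}
With $K(v,u)=C_0\min(1,T|v-u|)$ we have, for all $y,v,u\in\R^d$,
\begin{align}
|v-u|\int_0^Th^\sharp(y+s(v-u))\dd s&\le K(v,u)\norm h_\W,\label{line}\\
|v-u|\int_0^T\norm{h'\,h(\cdot+y+s(v-u))}_\W\dd s&\le K(v,u)\norm{h'}_\W\norm h_\W .\label{bil}
\end{align}
\end{lem}

\begin{proof}
By \eqref{atoms} it suffices to prove \eqref{curve} with the indicator of a unit ball $B$ in place of $h^\sharp$ and with $1$ in place of $\norm h_\W$. Since $|\dot x-u|\le|\dot x|+|u|$, we only have to bound
\[
|u|\int_I\one_B(x(s)-su)\dd s
\]
for $u\neq0$. This quantity is at most $|I||u|$. For a second bound, let $e=u/|u|$ and $p(s)=e\cdot(x(s)-su)$, and let $J=e\cdot B$, an interval of length $2$. Then $|u|=e\cdot\dot x-\dot p$, so the quantity is at most
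\[
\int_I(e\cdot\dot x-\dot p)\one_J(p)\dd s\le\int_I|\dot x|\dd s+2 .
\]
This proves \eqref{curve}. A constant curve gives \eqref{line}. To obtain \eqref{bil}, replace $y$ by $x+y$ in \eqref{line}, multiply by $h'^\sharp(x)$ and integrate in $x$.
\end{proof}

Put $\kappa=C_0|S^{d-1}|$ and $g(v)=2\norm{f^0(\cdot,v)}_\W$, and define
\[
K^+(\Psi,\Psi')(v)=\iint K(v,u)\Psi(v^*)\Psi'(u^*)\dd u\dd\omega,\qquad
\Lambda\Psi(v)=\iint K(v,u)\Psi(u)\dd u\dd\omega .
\]
For fixed $\omega$, the map \eqref{law} is an involution which preserves Lebesgue measure and $K$. Therefore
\[
\int\varphi K^+(\Psi,\Psi')\dd v=\iiint K(v,u)\varphi(v^*)\Psi(v)\Psi'(u)\dd v\dd u\dd\omega .
\]
We also note that $\jb{v^*}^2+\jb{u^*}^2=\jb v^2+\jb u^2$, and that $\jb{v^*}$, $\jb{u^*}$ and $|v-u|$ are at most $\jb v\jb u$.

For large data we need the inequality
\begin{equation}\label{povzner}
K(v,u)\int\big(\jb{v^*}^m+\jb{u^*}^m\big)\dd\omega\le\gamma_m\jb v^m+C_mT|v-u|\jb u^m,\qquad m\ge1,
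\end{equation}
where $\gamma_m=2C_0\int(|\omega_1|^m+(1-\omega_1^2)^{m/2})\dd\omega$ decreases to $0$ as $m\to\infty$. It follows from
\[
\jb{v^*}\le|v-(v\cdot\omega)\omega|+\jb u,\qquad\jb{u^*}\le|v\cdot\omega|+\jb u
\]
and from $(p+q)^m\le2p^m+C'_mq^m$ for $p,q\ge0$.

We now fix the constants of Theorem~\ref{main}, whose two parts we call Case 1 and Case 2. In Case 1 let $\delta_0=1/(40\kappa)$, $\alpha=4\delta_0$ and $k=2$. In Case 2 let $\alpha=4A$, choose $m\ge2$ with $\gamma_m\alpha e^{\kappa\alpha}\le1/8$, and let $k=2m$. In both cases $|g|_0\le\alpha/2$, and we put $B=2e^{\kappa\alpha}|g|_k$. In Case 2 the time $T$ will be taken small in terms of $d$, $A$ and $B$. This happens only in Lemmas~\ref{lem_major} and \ref{lem_paths}.

\begin{lem}\label{lem_major}
There is $\Phi\ge0$ with $|\Phi|_0\le\alpha$, $|\Phi|_k\le B$ and
\[
\Phi=\mathcal T\Phi:=e^{\Lambda\Phi}\big(g+K^+(\Phi,\Phi)\big).
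\]
\end{lem}

\begin{proof}
The map $\mathcal T$ is monotone. If it preserves the two bounds, the increasing limit of $\mathcal T^N0$ has the required properties. So let $|\Psi|_0\le\alpha$ and $|\Psi|_k\le B$. Then $\Lambda\Psi\le\kappa\alpha$.

\textbf{Case 1.} Here $\kappa\alpha=1/10$, and
\[
|\mathcal T\Psi|_0\le e^{1/10}\Big(\frac\alpha2+\kappa\alpha^2\Big)\le\alpha,\qquad
|\mathcal T\Psi|_2\le\frac B2+2e^{1/10}\kappa\alpha B\le B .
\]

\textbf{Case 2.} By symmetry, $|K^+(\Psi,\Psi)|_k$ is the integral of $K(\jb{v^*}^k+\jb{u^*}^k)\Psi(v)\Psi(u)$ over $|u|\le|v|$. Hence \eqref{povzner} with exponent $k$ gives
\[
|\mathcal T\Psi|_k\le e^{\kappa\alpha}\big(|g|_k+\gamma_k\alpha B+2C_kTB^2\big)\le\tfrac58B+O(T).
\]
Moreover, $e^{\Lambda\Psi}\le1+e^{\kappa\alpha}\kappa TB\jb v$ and $|K^+(\Psi,\Psi)|_0\le\kappa TB^2$. Thus $|\mathcal T\Psi|_0\le\alpha/2+O(T)$, and both bounds are preserved for small $T$.
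\end{proof}

\subsection{The Duhamel series}
For $\eps\ge0$ consider the Enskog operators $Q_\eps^-(F,F')=F\,L_\eps F'$ and $Q_\eps^+$, where
\begin{align*}
L_\eps F'(x,v)&=\iint F'(x+\eps\omega,u)((v-u)\cdot\omega)_+\dd u\dd\omega,\\
Q^+_\eps(F,F')(x,v)&=\iint F(x,v^*)F'(x-\eps\omega,u^*)((v-u)\cdot\omega)_+\dd u\dd\omega .
\end{align*}
If $F\ge0$ and $\norm{F(\cdot,v)}_\W\le\Psi(v)$, then \eqref{line} and \eqref{bil} give, almost everywhere,
\begin{equation}\label{bilQ}
\begin{aligned}
\int_0^T(L_\eps U(s)F)(x+sv,v)\dd s&\le\Lambda\Psi(v),\\
\int_0^T\norm{Q_\eps^+(U(s)F,U(s)F)(\cdot,v)}_\W\dd s&\le K^+(\Psi,\Psi)(v).
\end{aligned}
\end{equation}

A \emph{signed tree} is either a leaf $\bullet$ or an expression $(\sigma,\sigma')^\pm$ formed from two signed trees. Let $|\sigma|$ be the number of leaves and $\sgn\sigma$ the product of all signs. Define the nonnegative functions
\begin{equation}\label{rec}
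f_{\bullet,\eps}(t)=U(t)f^0,\qquad
f_{(\sigma,\sigma')^\pm,\eps}(t)=\int_0^tU(t-s)Q^\pm_\eps(f_{\sigma,\eps},f_{\sigma',\eps})(s)\dd s .
\end{equation}

\begin{lem}\label{lem_series}
For every $\eps\ge0$ there is $F$ with $\norm{F(\cdot,v)}_\W\le\Phi(v)$ such that
\begin{equation}\label{series}
\sum_\sigma2^{|\sigma|}f_{\sigma,\eps}(t)\le U(t)F,\qquad0\le t\le T .
\end{equation}
The function $f=\sum_\sigma\sgn\sigma\,f_{\sigma,0}$ is a mild solution. There is at most one nonnegative mild solution.
\end{lem}

\begin{proof}
Let $S_N$ be the sum in \eqref{series} restricted to $|\sigma|\le N$. Then $S_{N+1}(0)=2f^0$ and
\[
0\le(\partial_t+v\cdot\nabla_x)S_{N+1}\le Q^+_\eps(S_N,S_N)+S_{N+1}L_\eps S_N .
\]
The first inequality shows that $S_N(t)\le U(t)\bar S_N$, where $\bar S_N=U(-T)S_N(T)$. Suppose that $\norm{\bar S_N(\cdot,v)}_\W\le\Phi(v)$, as is the case for $N=0$. Gronwall's inequality along characteristics and \eqref{bilQ} give $\norm{\bar S_{N+1}(\cdot,v)}_\W\le\mathcal T\Phi(v)=\Phi(v)$. Monotone convergence proves \eqref{series}. By \eqref{series} and \eqref{bilQ} we may sum \eqref{rec} with signs, so $f$ is a mild solution.

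Let $f_1,f_2$ be nonnegative mild solutions. Put $D=f_1-f_2$ and $S=f_1+f_2$, so that $S\le U(t)F'$ for some $F'\in\X_2$, and let
\[
J(t)=\int_0^t\iiint|v-u|\,|D(s,x,v)|\,S(s,x,u)\jb u^2\dd u\dd v\dd x\dd s<\infty .
\]
The equation $2(\partial_t+v\cdot\nabla_x)D=Q(D,S)+Q(S,D)$ shows that $|D(s)|\le U(s)\bar D$ for $s\le t$, with $\norm{\bar D}_{L^1}\lesssim J(t)$. It also gives
\[
2(\partial_t+v\cdot\nabla_x)|D|\le Q^+(|D|,S)+Q^+(S,|D|)+Q^-(S,|D|)-Q^-(|D|,S).
\]
Integrating against $\jb v^2$ and using the conservation of energy in \eqref{law}, we get $\norm{\jb v^2D(t)}_{L^1}\lesssim J(t)$. Now split $J$ at $|u|=R$ and use \eqref{line} for $|u|>R$. This yields
\[
J(t)\lesssim\jb R\norm{F'}_{\X_2}\int_0^tJ(s)\dd s+\norm{\one_{\{|u|>R\}}F'}_{\X_2}J(t).
\]
For large $R$ the last term is absorbed, and $J=0$ follows.
\end{proof}

\subsection{Estimates for diagrams}
The \emph{type} of a diagram is its combinatorial structure, including any marked lines. For each type we fix a numbering $1,\dots,n$ of the particles, an order $a(c),b(c)$ of the incoming lines at each encounter, and a reference line $a_0$. A \emph{copy} of the type is an $n$-tuple $\mathbf z$ for which all its encounters take place.

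The \emph{parameters} of a type are the initial velocities $v_i$, the vectors $\omega_c$ and the times $t_c\le T$, where $t_c$ has to exceed the birth times of $a(c)$ and $b(c)$. The velocity of each line is a polynomial in the $v_i$ and $\omega_c$. On the set of parameters we use the measure
\[
\mathrm d\lambda=\prod_c\big((v_{a(c)}-v_{b(c)})\cdot\omega_c\big)_+\dd t_c\dd\omega_c\ \prod_i\mathrm dv_i ,
\]
which does not depend on $\eps$. Since a diagram is a tree, the parameters and the point $y=x_{a_0}(0)$ determine all lines:
\[
x_a(t)=y+\xi_{a,\eps}+tv_a,\qquad|\xi_{a,\eps}-\xi_{a,0}|\le n\eps .
\]
Here $\xi_{a,\eps}$ is a function of the parameters, defined also for $\eps=0$. We put
\[
\Pi_\eps(y)=\prod_{i=1}^nf^0(y+\xi_{i,\eps},v_i).
\]

\begin{lem}\label{lem_multi}
On the set of copies of a type,
\begin{equation}\label{jac}
\mu^n\prod_if^0(z_i)\dd\mathbf z=\mu\,\Pi_\eps(y)\dd y\dd\lambda .
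\end{equation}
For $\eps\ge0$ and fixed $(v_i)$, $(\omega_c)$,
\begin{equation}\label{multi}
\int\norm{\Pi_\eps}_\W\prod_c|v_{a(c)}-v_{b(c)}|\dd t_c\le\prod_cK(v_{a(c)},v_{b(c)})\prod_ig(v_i).
\end{equation}
\end{lem}

\begin{proof}
Neither statement depends on the reference line, and both are clear for $n=1$. For $n>1$, delete an encounter $c=\{a,b\}$ with maximal support together with its outgoing lines. Two diagrams remain, and we take $a$ and $b$ as their reference lines. For fixed parameters of these diagrams, the encounter occurs exactly when
\[
x_b(0)=x_a(0)+t_c(v_a-v_b)+\eps\omega_c,\qquad(v_a-v_b)\cdot\omega_c>0,
\]
with $t_c\in(\max(t_a,t_b),T]$. The map $(t_c,\omega_c)\mapsto x_b(0)$ is injective, with Jacobian $\eps^{d-1}(v_a-v_b)\cdot\omega_c$. As $\mu\eps^{d-1}=1$, induction gives \eqref{jac}.

Let $\Pi'$ and $\Pi''$ be the products belonging to the two smaller diagrams. Up to a translation,
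\[
\Pi_\eps=\Pi'\,\Pi''(\cdot+t_c(v_a-v_b)+\eps\omega_c).
\]
We integrate in $t_c$ first, using \eqref{bil}, and obtain \eqref{multi} by induction.
\end{proof}

By \eqref{mecke} and \eqref{jac}, the encounters of any diagram in $\cG(Z)$ almost surely have distinct times.

\begin{lem}\label{lem_defect}
For each type,
\begin{equation}\label{limit}
\lim_{\eps\to0}\int\norm{\Pi_\eps-\Pi_0}_{L^1}\sum_i\jb{v_i}^2\dd\lambda=0 .
\end{equation}
For $\lambda$-almost all parameters, the copy is admissible and not defective once $\eps$ is small. Consequently, for fixed $N$ and with $D$ ranging over the diagrams in $\cG(Z)$ with at most $N$ particles,
\begin{equation}\label{counts}
\E\sum_D1=O(\mu),\qquad\E\sum_{D\text{ defective}}\ \sum_{j\in D}\jb{v_j}^2=o(\mu).
\end{equation}
\end{lem}

\begin{proof}
For almost all parameters the factors of $\Pi_\eps$ lie in $L^1\cap L^\infty$. Hence $\Pi_\eps\to\Pi_0$ in $L^1$, by continuity of translations. For $n\eps<1$, the function $\Pi_\eps$ is dominated by the product $\Pi_0$ formed with $(f^0)^\sharp\in\X_2$. So \eqref{multi} and dominated convergence give \eqref{limit}.

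Let $a,b$ be distinct lines which share no encounter. The tree joins them by a sequence $a=\ell_0,c_1,\ell_1,\dots,c_r,\ell_r=b$ with $r\ge2$. For $\eps=0$ the four lines of an encounter pass through one point, so
\[
x_a(t)-x_b(t)=\sum_{l=1}^r(t-t_{c_l})p_l,\qquad p_l=v_{\ell_{l-1}}-v_{\ell_l}.
\]
We claim that $p_1$ and $p_2$ are linearly independent for almost all $(v_i)$, $(\omega_c)$. By analyticity it is enough to find one such choice. The line $\ell_1$ is incoming at one of $c_1,c_2$ at least, say at $c_2$. Let $\ell'$ be the other incoming line of $c_2$. As the diagram is a tree, the velocities at $c_1$ depend neither on $\omega_{c_2}$ nor on the particles in $S_{\ell'}$. The velocity of a line can be prescribed by giving that velocity to all particles in its support. Thus we can first make the four velocities at $c_1$ distinct, so that $p_1\neq0$. We can then choose $v_{\ell'}$ and $\omega_{c_2}$ so that $p_2$ is nonzero and has any given direction. This proves the claim.

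When $p_1,p_2$ are independent, $\sum_lt_{c_l}p_l\notin\R\sum_lp_l$ for almost all times. The lines $a,b$ then keep a positive distance on $[0,T]$ for $\eps=0$, and a distance larger than $\eps$ for small $\eps$. So the copy is not defective. It is then admissible, because two initial lines which share an encounter are more than $\eps$ apart before it. Finally, \eqref{counts} follows from \eqref{mecke}, Lemma~\ref{lem_multi} and \eqref{limit}, since only finitely many types occur.
\end{proof}

A \emph{path} from a line $a$ to a particle $j$ is a diagram in which $a$ and the initial line of $j$ are marked, and which contains no smaller diagram with both. Inside any diagram, each line and each particle are joined by exactly one path. It consists of the chain that connects them in the tree, together with the pasts of the lines along this chain and of the lines adjacent to its encounters.

\begin{lem}\label{lem_paths}
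There is $G\in L^1(\R^d)$, independent of $\eps$, such that for all $\varphi\ge0$,
\[
\sum_{\text{types of paths}}\int\varphi(v_a)\jb{v_j}^2\norm{\Pi_\eps}_\W\dd\lambda\le\int\varphi\,G\dd v .
\]
\end{lem}

\begin{proof}
By \eqref{multi}, we may give each type the weight $\prod_cK\prod_ig$, integrated over the $v_i$ and $\omega_c$. Summed over all types of pasts of a line, the distribution of the velocity of that line is the least nonnegative solution of $\Psi=g+K^+(\Psi,\Psi)$. It is therefore at most $\Phi$.

Let $G_0=\jb v^2g$ and $\psi_0=0$, and define
\begin{align*}
\psi_{N+1}(v)&=\iint K(v,u)\Big[G_N(u)+\Phi(u)\big(\psi_N(v^*)+\psi_N(u^*)\big)\Big]\dd u\dd\omega,\\
G_{N+1}&=G_0+\psi_{N+1}\Phi+K^+(G_N,\Phi)+K^+(\Phi,G_N)\\
&\quad+\iint K(v,u)\Phi(v^*)\Phi(u^*)\psi_N(u)\dd u\dd\omega .
\end{align*}
Consider the paths whose chain has at most $N$ encounters, and include the factor $\jb{v_j}^2$ in their weight. We claim that $G_N$ bounds the resulting distribution of $v_a$. We also claim that $\psi_N(v)$ bounds the total weight of those paths in which $a$ is incoming at the first encounter of the chain, when the past of $a$ is omitted and $v_a=v$ is given.

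Both claims follow by induction from the first step of the chain. The branches of the tree at that step involve disjoint sets of particles, so their weights multiply.
\begin{itemize}
\item If the chain has no encounter, then $a$ is the initial line of $j$. This gives $G_0$.
\item Suppose that $a$ is incoming at the first encounter $\{a,b\}$. If the chain continues along $b$, the rest is a path from $b$. If it continues along an outgoing line, that line must be incoming at the next encounter, and $b$ contributes only its past. This gives $\psi_{N+1}$, and restoring the past of $a$ gives $\psi_{N+1}\Phi$.
\item Suppose that the first encounter creates $a=(b,b')$. The chain continues along $b$, along $b'$ or along $(b',b)$. This gives the last three terms of $G_{N+1}$.
\end{itemize}
Both sequences increase, and we let $G=\sup_NG_N$. The norms below are finite for each $N$ by induction, and monotonicity allows us to use the same index on both sides.

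\textbf{Case 1.} We have
\begin{align*}
\norm{\psi_N}_{L^\infty}&\le\kappa|G_N|_0+2\kappa\alpha\norm{\psi_N}_{L^\infty},\\
|G_N|_0&\le|g|_2+2\kappa\alpha|G_N|_0+(\alpha+\kappa\alpha^2)\norm{\psi_N}_{L^\infty}.
\end{align*}
Since $\kappa\alpha=1/10$, this gives $|G_N|_0\le2|g|_2$.

\textbf{Case 2.} By \eqref{povzner}, for small $T$,
\[
\iint K(v,u)\big(\jb{v^*}^m+\jb{u^*}^m\big)\Phi(u)\dd u\dd\omega\le(\gamma_m\alpha+C_mTB)\jb v^m\le\tfrac14\jb v^m .
\]
With $q_N=\sup_v\jb v^{-m}\psi_N(v)$ and $|\Phi|_{2m}\le B$ we obtain
\[
q_N\le\kappa T|G_N|_m+\tfrac14q_N,\qquad
|G_N|_m\le|g|_{m+2}+\tfrac14|G_N|_m+(B+\kappa B^2)q_N .
\]
For small $T$ this gives $|G_N|_m\le2|g|_{m+2}\le2|g|_k$.
\end{proof}

\section{Convergence of the particle system}\label{sec_conv}
We show that an isolated regular component reproduces the Duhamel series exactly, and that all but $o(\mu)$ particles belong to regular components which remain isolated.

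\subsection{The motion of a regular component}
A \emph{history} $\eta$ has a signed tree, a set of particles, a time $t_\eta$ and a line. A history with tree $\bullet$ is a particle, with time $0$ and its initial line. A history with tree $(\sigma,\sigma')^\pm$ is a pair of histories with trees $\sigma,\sigma'$ and disjoint sets of particles, whose lines $a,b$ have an encounter later than both their times. Its time is the time of this encounter. Its line is $(a,b)$ for the sign $+$, and $a$ for the sign $-$. We write $\sgn\eta$ for the sign of the tree and $z_\eta(t)$ for the state of the line at time $t$.

A history is determined by its tree and the tuple of its particles. Its particles and encounters form a diagram, and we take the line of the history as the reference line. Writing out \eqref{rec} in weak form gives, by induction on $\sigma$ and for all $\eps\ge0$,
\begin{equation}\label{image}
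\iint\varphi\,f_{\sigma,\eps}(t)\dd x\dd v=\int_{P_\sigma(t)}\int\varphi(y+tv_{a_0},v_{a_0})\,\Pi_\eps(y)\dd y\dd\lambda .
\end{equation}
Here $P_\sigma(t)$ is the set of parameters whose times are at most $t$ and increase towards the root of $\sigma$.

\begin{lem}\label{lem_regular}
Almost surely the following holds. If a regular component $\cC$ of a subset of $Z$ evolves in isolation, its particles move along lines of $\cG(\cC)$, and for $t\le T$
\[
\sum_{i\in\cC}\delta_{z_i(t)}=\sum_{\eta\text{ in }\cC,\ t_\eta\le t}\sgn\eta\ \delta_{z_\eta(t)} .
\]
\end{lem}

\begin{proof}
Let $\chi_a(t)$ be the sum of the signs of the histories with line $a$ and time at most $t$. At $t=0$ it equals $1$ for initial lines and $0$ for all others. Consider an encounter $c=\{a,b\}$. Histories with lines $a$ and $b$ and times less than $t_c$ lie on different sides of $c$ in the tree $\cG(\cC)$, so they are automatically disjoint. Hence, at time $t_c$, both $\chi_a$ and $\chi_b$ decrease by $\chi_a(t_c-)\chi_b(t_c-)$, and the two outgoing lines receive this value.

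It follows that $\chi$ takes only the values $0$ and $1$. Call a line occupied while $\chi_a=1$. The occupied lines describe a motion of the spheres of $\cC$, with a collision at every encounter of two occupied lines.

To see that this is the hard-sphere motion, we exclude other contacts. Since $\cC$ is regular, two lines can touch only if they share an encounter. Its two incoming lines are more than $\eps$ apart before it and are not both occupied after it. Its two outgoing lines move apart. An incoming and an outgoing line are never occupied at the same time.
\end{proof}

\subsection{The contaminated set}\label{sec_cont}
We now consider the true evolution of $Z$, or of a subset of $Z$. A line $a$ \emph{hits} particle $i$ at time $s\in(t_a,T]$ if
\[
|x_i(s)-x_a(s)|=\eps,\qquad(v_a-v_i(s-))\cdot(x_i(s)-x_a(s))>0 .
\]
There are finitely many hits, so the following definition can be read in chronological order.

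\begin{definition}
The \emph{contamination time} $\tau_\cC$ of a component $\cC$ is $0$ if $\cC$ is not regular. Otherwise it is the first time $s$ at which a line of $\cG(\cC)$ hits a particle $i$ with $\tau_i<s$, and it is $\infty$ if there is no such time. Here $\tau_i$ is the contamination time of the component of $i$.
\end{definition}

All lines of $\cG(\cC)$ count in this definition, whether or not a particle moves along them. This is the reason for part (b) of the next lemma.

\begin{lem}\label{lem_delete}
Almost surely the following holds for $Z$ and for each of its subsets.
\begin{enumerate}[(a)]
\item At times $s\le T$ with $s<\tau_\cC$, no particle of $\cC$ collides with a particle outside $\cC$.
\item Let $\cC$ be regular and $S\subset\cC$. At times $s\le T$ with $s<\tau_\cC$, the states of the particles outside $\cC$, and the set of those that are contaminated, are the same for $Z$ and for $Z\setminus S$.
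\end{enumerate}
\end{lem}

\begin{proof}
(a) Consider the first collision that violates the claim for some component. Suppose that it occurs at time $s<\tau_\cC$, between $j\in\cC$ and $i\in\cC'\ne\cC$. Before $s$ the component $\cC$ has been isolated, so by Lemma~\ref{lem_regular} the particle $j$ arrives along a line of $\cG(\cC)$. This line hits $i$, which forces $\tau_{\cC'}\ge s$. Hence $\cC'$ is also regular and has been isolated before $s$, and $i$ arrives along a line of $\cG(\cC')$. These two lines have an encounter, which contradicts $\cC\ne\cC'$.

(b) The components of $Z\setminus S$ are the components of $Z$ other than $\cC$, together with the components of $\cC\setminus S$. The latter are regular by Lemma~\ref{lem_graph}(a). We argue by induction over the finitely many times of collisions and hits in the two evolutions, and add to the claim that no particle of $\cC\setminus S$ is contaminated. At time $0$ all this is true.

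Assume it before a time $s<\tau_\cC$. Every line of $\cG(\cC\setminus S)$ is a line of $\cG(\cC)$, so it hits no previously contaminated particle at time $s$. Thus $\cC\setminus S$ remains uncontaminated. By (a), applied to both configurations, the particles outside $\cC$ can collide at time $s$ only with each other. They have the same incoming states in both evolutions, so they undergo the same collisions and the same contaminations.
\end{proof}

\begin{lem}\label{lem_gronwall}
Let $W(t)=\sum_{j:\,\tau_j\le t}\jb{v_j(0)}^2$. Then $\E W(T)=o(\mu)$.
\end{lem}

\begin{proof}
\emph{The initial value.} Let $j$ belong to a component that is not regular. By Lemma~\ref{lem_graph}(b), $j$ lies in a defective diagram. If this diagram has more than $N$ particles, it contains more than $N$ paths to $j$. Therefore
\[
W(0)\le\frac1N\sum_{\text{paths}}\jb{v_j}^2+\sum_{D\text{ defective}}\ \sum_{j\in D}\jb{v_j}^2,
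\]
where $D$ has at most $N$ particles and the velocities are the initial ones. By \eqref{mecke}, \eqref{jac}, Lemma~\ref{lem_paths} and \eqref{counts}, the expectation is at most $\mu|G|_0/N+o(\mu)$. Since $N$ is arbitrary, $\E W(0)=o(\mu)$.

\emph{The growth.} Let $j\in\cC$ with $0<\tau_\cC\le t$. At time $\tau_\cC$ some line $a$ of $\cG(\cC)$ hits a particle $i$ with $\tau_i<\tau_\cC$. Let $S$ be the set of particles of the path from $a$ to $j$ in $\cG(\cC)$. By Lemma~\ref{lem_delete}(b), particle $i$ has the same contamination time, and the same position at time $\tau_\cC$, in the evolution of $Z\setminus S$. Hence
\[
W(t)-W(0)\le\sum_{\text{paths}}\jb{v_j}^2\sum_{i\in Z\setminus S}\one\big\{|x_a(s)-x_i(s)|=\eps\text{ for some }s\in(\tau_i,t]\big\},
\]
where $x_i$ and $\tau_i$ are computed from $Z\setminus S$ alone. The right-hand side has the form required in \eqref{mecke}. With $a$ as the reference line, \eqref{mecke} and \eqref{jac} give
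\begin{equation}\label{decoupled}
\E W(t)\le\E W(0)+\mu\sum_{\text{types of paths}}\int\jb{v_j}^2\ \E\sum_{i\in Z:\,\tau_i<t}\int_{Y_i}\Pi_\eps(y)\dd y\dd\lambda .
\end{equation}
Now $x_i$ and $\tau_i$ refer to the evolution of $Z$ and do not depend on $y$ or on the parameters. The set $Y_i$ is the image of $(\tau_i,t]\times S^{d-1}$ under
\[
(s,\omega)\mapsto x_i(s)-sv_a+\eps\omega .
\]
The Jacobian of this map is at most $\eps^{d-1}|v_i(s)-v_a|$. By the area formula and \eqref{curve},
\begin{align*}
\mu\int_{Y_i}\Pi_\eps\dd y&\lesssim\int_{\tau_i}^t|v_i(s)-v_a|\,\Pi_\eps^\sharp(x_i(s)-sv_a)\dd s\\
&\lesssim\norm{\Pi_\eps}_\W\Big(\min\big(1,(t-\tau_i)|v_a|\big)+\int_{\tau_i}^t|v_i(s)|\dd s\Big).
\end{align*}
By Lemma~\ref{lem_delete}(a), each component that is uncontaminated at time $s$ has kept its energy. The total energy is conserved as well, so $\sum_{\tau_i\le s}\jb{v_i(s)}^2=W(s)$. Thus, for any $R>0$, the sum over $i$ of the last bracket is at most
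\[
(1+R)\int_0^tW(s)\dd s+\one_{\{|v_a|>R\}}W(t).
\]
We insert this into \eqref{decoupled} and apply Lemma~\ref{lem_paths}. With $C=C(d)$ we obtain
\[
\E W(t)\le\E W(0)+C(1+R)|G|_0\int_0^t\E W(s)\dd s+C\,\E W(t)\int_{|v|>R}G\dd v .
\]
Here $\E W(t)\le\mu\norm{f^0}_{\X_2}<\infty$. Choose $R$, independently of $\eps$, such that the last term is at most $\frac12\E W(t)$. Gronwall's inequality gives $\E W(T)=O(\E W(0))=o(\mu)$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{main}]
Let $f$ be the solution from Lemma~\ref{lem_series}. Fix $N\ge1$, and let $\mathcal H$ be the set of histories in $Z$ with at most $N$ particles. Define
\[
\nu_t^{(n)}=\mu^{-n}\sum\ \prod_{l=1}^n\big(\sgn\eta_l\,\one_{\{t_{\eta_l}\le t\}}\big)\ \delta_{(z_{\eta_1}(t),\dots,z_{\eta_n}(t))},
\]
where the sum runs over the $n$-tuples of pairwise disjoint histories in $\mathcal H$. Let $\mu^nM_n$ be the number of these tuples. Single particles are histories, so in total variation
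\begin{equation}\label{tv}
\norm{\pi_t^{(n)}}\le M_n,\qquad\norm{\nu_t^{(n)}}\le M_n .
\end{equation}

\emph{Expectations.} Put
\[
f_N=\sum_{|\sigma|\le N}\sgn\sigma\,f_{\sigma,0},\qquad p=\sum_{|\sigma|\le N}\norm{f_{\sigma,0}(T)}_{L^1}\le\alpha .
\]
We compute $\E\nu_t^{(n)}$ and $\E M_n$ by \eqref{mecke}, applying \eqref{jac} to each of the $n$ histories. By Lemmas~\ref{lem_mecke} and \ref{lem_defect}, the probability of admissibility tends to $1$ for almost all parameters and reference points. In \eqref{image}, only $\Pi_\eps$ depends on $\eps$. Hence \eqref{limit} gives
\begin{equation}\label{means}
\sup_{t\le T}\norm{\E\nu_t^{(n)}-f_N(t)^{\otimes n}}\to0,\qquad\E M_n\to p^n .
\end{equation}

\emph{Overlapping histories.} Call $\eta\in\mathcal H$ \emph{clean} if its diagram lies in no defective diagram with at most $2N$ particles. Let $V$ be the number of histories in $\mathcal H$ that are not clean. Let $Y$ be the number of pairs $(\eta,\eta')\in\mathcal H^2$ which share a particle and have $\eta$ clean. If $S$ is the set of particles of such a pair, then $\cG(S)$ is connected, and it is a diagram by Lemma~\ref{lem_graph}(b). A set of at most $2N$ particles carries a bounded number of histories, so \eqref{counts} gives
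\[
\E V=o(\mu),\qquad\E Y=O(\mu).
\]
We have $(M_1-\mu^{-1}V)^2\le M_2+\mu^{-2}Y$. By \eqref{means}, the variance of $M_1-\mu^{-1}V$ tends to $0$, and therefore $M_1\to p$ in probability. For $n\ge2$, counting the tuples that contain an overlapping pair gives
\[
0\le M_1^n-M_n\le n^2M_1^{n-2}\big(\mu^{-2}Y+\mu^{-1}VM_1\big)\to0
\]
in probability. Thus $M_n\to p^n$ in probability. As $M_n\ge0$ and the means converge, it follows that
\begin{equation}\label{ui}
\E|M_n-p^n|\to0\qquad\text{for all }n\ge1 .
\end{equation}

\emph{Comparison with the particle system.} Let $\Delta=\{j:\tau_j\le T\}$, so that $\E|\Delta|=o(\mu)$ by Lemma~\ref{lem_gronwall}. Every history lies in a single component. Lemmas~\ref{lem_regular} and \ref{lem_delete}(a) apply to all components outside $\Delta$, and hence
\[
\mu\sup_{t\le T}\norm{\pi_t^{(1)}-\nu_t^{(1)}}\le|\Delta|+\#\{\eta\in\mathcal H\text{ in }\Delta\}+\#\{\text{histories }\eta\notin\mathcal H\}.
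\]
The last term has expectation at most $2^{-N}\alpha\mu$, by \eqref{mecke}, \eqref{image} and \eqref{series}. Let $n_j$ be the number of clean histories containing $j$. Then $\sum_jn_j^2\le NY$, so the middle term is at most $V+(NY|\Delta|)^{1/2}$, which has expectation $o(\mu)$. We conclude that
\begin{equation}\label{one}
\limsup_{\eps\to0}\ \E\sup_{t\le T}\norm{\pi_t^{(1)}-\nu_t^{(1)}}\le2^{-N}\alpha .
\end{equation}

\emph{Properties (i)--(iii).} Comparing $\pi_t^{(n)}$ and $\nu_t^{(n)}$ with the tensor powers of $\pi_t^{(1)}$ and $\nu_t^{(1)}$, we find
\[
\norm{\pi_t^{(n)}-\nu_t^{(n)}}\le nM_1^{n-1}\norm{\pi_t^{(1)}-\nu_t^{(1)}}+2(M_1^n-M_n).
\]
We use this bound on the event $M_1\le\alpha+1$. On its complement we use \eqref{tv}, and the contribution tends to $0$ by \eqref{ui}. Together with \eqref{means} and \eqref{one}, this gives
\[
\limsup_{\eps\to0}\ \sup_{t\le T}\norm{F_n^\eps(t)-f_N(t)^{\otimes n}}_{L^1}\le n(\alpha+1)^n2^{-N}.
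\]
By \eqref{series}, $\norm{f_N(t)-f(t)}_{L^1}\le2^{-N}\alpha$. Letting $N\to\infty$ proves (ii). In particular $f\ge0$, so that (i) follows from Lemma~\ref{lem_series}.

For bounded $\varphi$, property (iii) follows by expanding the second moment of the difference and using (ii) for $n=1,2$. It remains to control large velocities. By \eqref{mecke} and the conservation of mass and energy in both dynamics,
\[
\iint\jb v^2F_1^\eps(t)\dd x\dd v\le\iint\jb v^2f^0\dd x\dd v=\iint\jb v^2f(t)\dd x\dd v .
\]
The integrals over $|v|\le R$ converge uniformly in $t$ by (ii). Subtracting them and using \eqref{series}, we obtain
\[
\limsup_{\eps\to0}\ \sup_{t\le T}\iint_{|v|>R}\jb v^2\big(F_1^\eps(t)+f(t)\big)\dd x\dd v\le2\int_{|v|>R}\jb v^2\Phi\dd v .
\]
The right-hand side tends to $0$ as $R\to\infty$, which proves (iii).
\end{proof}

\end{document}
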